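\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Universality of symmetry crossovers\\ for random matrix ensembles with general potentials}
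\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove bulk universality of the crossovers between symmetry classes for ensembles with a general confining potential. The models are Hermitian matrices with weakly broken orthogonal or symplectic symmetry, the log-gas with charges one and two, and weakly asymmetric real matrices. Wherever the equilibrium density is positive, all correlation functions converge to explicit Pfaffians, which depend on the potential only through that density. Two continuous derivatives of the potential suffice, and the spectrum may have any number of components. The proof rests on a linear equation for the skew prekernel whose right-hand side is the kernel of the unitary ensemble. The limiting equation has spurious solutions, which we exclude by positivity.
\end{abstract}

\section{Introduction and main results}

The local eigenvalue statistics of a large Hermitian random matrix are expected to depend only on its symmetry class. For invariant ensembles with a general potential this is a theorem in each of Dyson's three classes; see \cite{DKMVZ99,LL08} for the unitary class and \cite{DG07,Sh11,BEY14} for the other two. In a physical system, however, a symmetry is often only approximate. Following Dyson \cite{Dy62}, one then expects a continuous family of intermediate statistics, which should be universal as well.

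Several such families have been computed in exactly solvable models. Pandey and Mehta \cite{PM83,MP83} found the correlation functions that lead from the Gaussian orthogonal and symplectic ensembles to the unitary one. The orthogonal and symplectic classes are joined by a log-gas with charges one and two, solved on the circle by Forrester \cite{Fo84}; see also \cite{SS14}. A fourth family leads from real symmetric matrices to the real Ginibre ensemble. It was found by Efetov \cite{Ef97}, and its correlation functions were derived by Forrester and Nagao \cite{FN08}.

Much less is known away from the solvable weights. The recent preprint \cite{MPE26} concerns universality of the Pandey--Mehta statistics, to our knowledge in the setting of Wigner matrices; see also \cite{Ca26}. For weakly non-Hermitian ensembles there are universality results in the complex symmetry class \cite{ACV18,Am26}. For the four Pfaffian crossovers above, we know of no local limit theorem with a general potential. The two-charge gas on the line was introduced by Rider, Sinclair and Xu \cite{RSX13}, who deferred its local analysis even for the quadratic potential. The subsequent works \cite{DHR17,FL19} treat particle numbers and the skew-orthogonal polynomials of classical weights. The common obstacle is that these polynomials are unknown for a general potential, while the usual substitute, Widom's finite-rank reduction \cite{Wi99}, is tailored to the pure classes.

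In this paper we prove bulk universality for all four crossovers by one method. We make the following assumption throughout.

\begin{itemize}
\item[(A)] $V\in C^1(\R)$, $V(x)/\log|x|\to\infty$ as $|x|\to\infty$, and $V'$ grows at most polynomially. The probability measure minimizing $\iint\log|x-y|^{-1}d\mu(x)d\mu(y)+\int V d\mu$ has a density $\rho$ that is continuous on $\R$.
\end{itemize}
The last condition is automatic for $V\in C^2$ \cite{DKM98}. Nothing is assumed about the number of components of the support, or about the way $\rho$ vanishes. We fix $p\in\R$ with $\rho(p)>0$ and put
\[
\Lambda:=\pi\rho(p).
\]
In each model, $R_{n,\ell}$ denotes the $\ell$-point correlation function of the rescaled points $n(\lambda_j-p)$.

\medskip
We begin with Hermitian $n\times n$ matrices. Let $\Pi_1H:=\frac12(H+H^T)$. For even $n$, let $\Pi_4H:=\frac12(H+\mathsf JH^T\mathsf J^{-1})$, where $\mathsf J$ is the standard symplectic matrix. These are the orthogonal projections onto the real symmetric and the self-dual matrices. For $\beta\in\{1,4\}$ and $\tau>0$, let $\lambda_j$ be the eigenvalues of a matrix with density proportional to
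\begin{equation}\label{eq:herm}
\exp\Big(-\frac n2\Tr V(H)-\frac{n^2}{2\tau}\Tr(H-\Pi_\beta H)^2\Big).
\end{equation}
For quadratic $V$, these are the ensembles of Pandey and Mehta.

\begin{theorem}[\textbf{Crossovers to the unitary class}]\label{thm:PM}
Let $m(k)=k^{-1}e^{-\tau k^2}$ if $\beta=1$, and $m(k)=ke^{-\tau k^2}$ if $\beta=4$. For every $\ell$, locally uniformly on $\R^\ell$,
\[
\lim_{n\to\infty}R_{n,\ell}(x_1,\dots,x_\ell)=\Pf\begin{bmatrix}-\kappa(x_i-x_j)&S(x_i-x_j)\\-S(x_i-x_j)&J(x_i-x_j)\end{bmatrix}_{i,j=1}^\ell,
\]
where
\begin{equation}\label{eq:kappa}
\kappa(r):=\frac1\pi\int_0^\Lambda\frac{\sin kr}{m(k)}\,dk,\qquad S(r):=\frac{\sin\Lambda r}{\pi r},\qquad J(r):=\frac1\pi\int_\Lambda^\infty m(k)\sin kr\,dk.
\end{equation}
\end{theorem}

After unfolding to unit density, the limit is the Pandey--Mehta process. It depends on $V$, $p$ and $\tau$ only through $\tau\rho(p)^2$.

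\medskip
The two-charge gas consists of $L$ particles of charge $q_j=1$ and $M$ particles of charge $q_j=2$, at positions $\lambda_j\in\R$. The numbers $L,M$ are random, subject to $L+2M=n$. For $\gamma>0$, the weight of a configuration is
\begin{equation}\label{eq:two}
\frac{(\gamma n)^L}{L!\,M!}\prod_{i<j}|\lambda_i-\lambda_j|^{q_iq_j}\prod_je^{-nq_jV(\lambda_j)/2}.
\end{equation}
A fugacity of order $n$ is the regime in which both species have positive density.

\begin{theorem}[\textbf{Crossover between the orthogonal and symplectic classes}]\label{thm:two}
Let $m_1(k)=\gamma^2/k$, $m_2(k)=k/2$ and $m=m_1+2m_2$. For all $\ell$ and $q_1,\dots,q_\ell\in\{1,2\}$, the correlation function of particles with these charges converges locally uniformly to $\Pf[K_{q_iq_j}(x_i-x_j)]_{i,j=1}^\ell$, where
\[
K_{qq'}(r):=\frac1\pi\int_0^\Lambda\begin{pmatrix}-\sin kr&m_{q'}(k)\cos kr\\-m_q(k)\cos kr&-m_q(k)m_{q'}(k)\sin kr\end{pmatrix}\frac{dk}{m(k)}+\mathbf 1_{q=q'=1}\begin{pmatrix}0&0\\0&\frac{\gamma^2}2\sgn r\end{pmatrix}.
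\]
\end{theorem}

\medskip
Finally, let $Q:\C\to\R$ be continuous, with $Q(\bar z)=Q(z)$ and $|Q(x+iy)-V(x)|\le Cy^2$. For instance, one may take $Q(z)=V(\re z)$. Consider real $n\times n$ matrices $X$, with eigenvalues $\lambda_j$ and antisymmetric part $X_a=\frac12(X-X^T)$, and with density proportional to
\begin{equation}\label{eq:real}
\exp\Big(-\frac n2\sum_{j=1}^nQ(\lambda_j)-\frac{n^2}{2\tau}\Tr X_aX_a^T\Big).
\end{equation}
This is integrable for large $n$. The choice $Q(z)=\frac12\re z^2$ gives the weakly asymmetric real elliptic ensemble. We record the eigenvalues in $\R\cup\C_+$, where $\C_+$ is the open upper half-plane. The reference measure is length on $\R$ and area on $\C_+$.

\begin{theorem}[\textbf{Crossover to the real Ginibre class}]\label{thm:real}
Let $v_z(k):=(e^{ikz},t_z(k))^T$, where $t_z(k):=ie^{ikz}/k$ for $z\in\R$, and $t_z(k):=i\erfc(\im z/\sqrt\tau)e^{ik\bar z}$ for $z\in\C_+$. For every $\ell$, uniformly on bounded sets, $R_{n,\ell}(z_1,\dots,z_\ell)$ converges to $\Pf[K(z_i,z_j)]_{i,j=1}^\ell$, where
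\[
K(z,z'):=\frac i{2\pi}\,\mathrm{p.v.}\!\int_{-\Lambda}^\Lambda v_z(k)v_{z'}(-k)^T\,ke^{-\tau k^2}dk+\mathbf 1_{z,z'\in\R}\begin{pmatrix}0&0\\0&\frac12\sgn(z-z')\end{pmatrix}.
\]
\end{theorem}

The one-point functions give the macroscopic proportions of the species.

\begin{corollary}\label{cor}
Let $L$ be the number of unit charges in \eqref{eq:two}, or of real eigenvalues in \eqref{eq:real}. Then $\E L/n$ converges, respectively, to
\[
\frac\gamma\pi\int_\R\arctan\frac{\pi\rho(x)}\gamma\,dx,\qquad \frac1{2\sqrt{\pi\tau}}\int_\R\erf\big(\pi\sqrt\tau\rho(x)\big)\,dx.
\]
\end{corollary}

For $V(x)=x^2$, the first integral equals $\gamma\sqrt{2+\gamma^2}-\gamma^2$, in agreement with the exact partition function of \cite{RSX13}. The second extends the Gaussian formula of \cite{Ef97,BKLL23}.

\medskip
Our strategy is taken from the work of Atacan, Ayg\"un and Lee \cite{AAL26} on products of symplectic Ginibre matrices, which builds on \cite{ABK22}. They apply to the skew prekernel an operator that turns it into the kernel of the complex ensemble, up to boundary terms. Montel's theorem lets them pass to the limit in this equation, and antisymmetry selects the solution. We use the same scheme, with the operator that defines the skew product.

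Two new difficulties appear. First, the bounds needed for compactness come in \cite{AAL26} from explicit series, which are not available here. Second, our limiting equation holds only for frequencies in $(-\Lambda,\Lambda)$, so antisymmetry no longer gives uniqueness. We resolve both by using the positivity of the underlying measure. In the orthogonal cases this is done through the spin variables that Tribe and Zaboronski \cite{TZ14} used for the real Ginibre ensemble. In the symplectic case we use a moment inequality and the signs of certain Pfaffians. Our use of normal families and Paley--Wiener theory is in the tradition of \cite{LL08}; see also \cite{CW25}.

We do not treat the spectral edges, where the crossovers occur on a different scale of the parameters, and we obtain no rate of convergence.

\subsection*{Organization of the paper}
Section~\ref{sec:eq} puts the four models in a common form and derives the equation for the prekernel. Section~\ref{sec:asym} contains the estimates on weighted polynomials. In Section~\ref{sec:orth} we prove Theorem~\ref{thm:PM} for $\beta=1$, Theorems~\ref{thm:two} and~\ref{thm:real}, and Corollary~\ref{cor}. The case $\beta=4$ occupies Section~\ref{sec:symp}.

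\section{Equation for the prekernel and outline of proof}\label{sec:eq}

From now on all particle positions are multiplied by $n$. We take $n$ even; odd $n$ is treated in Section~\ref{sec:odd}. We refer to \eqref{eq:herm} with $\beta=1$ and $\beta=4$ as (OU) and (SU), to \eqref{eq:two} as (OS), and to \eqref{eq:real} as (OG). In the first three cases we set $Q(z):=V(\re z)$. Let
\[
w_n(z):=e^{-nQ(z/n)/2},\qquad\phi_j(z):=z^jw_n(z),\qquad\cW_n:=\operatorname{span}_\C\{\phi_0,\dots,\phi_{n-1}\}.
\]
We write $\|f\|:=\sup_\R|f|$ and $\cE f(x):=\frac12\int\sgn(x-y)f(y)\,dy$. Let $g$ be the centered Gaussian density of variance $\tau$. A subscript on an operator indicates the variable on which it acts.

\subsection{Pfaffian structure}

Each model is described by a number $a$, an operator $G$, a set $\fP$ and an operator $D$, as in the following table. The last column lists the function $m$ that will appear in the limit.
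\[
\begin{array}{c|ccccc}
&a&Gf&\fP&Df(t),\ t\in\fP&m(k)\\\hline
\text{(OU)}&1&g*f&\emptyset&&k^{-1}e^{-\tau k^2}\\
\text{(SU)}&0&g*f&\R&\frac12f'(t)&ke^{-\tau k^2}\\
\text{(OS)}&\gamma^2&f&\R&\frac12f'(t)&k+\gamma^2/k\\
\text{(OG)}&1&f&\C_+&i\erfc(\im t/\sqrt\tau)f(\bar t)&k^{-1}e^{\tau k^2}
\end{array}
\]
The skew product is
\begin{equation}\label{eq:B}
B(f,h):=a\int_\R(\cE Gf)\,Gh+B_{\rm p}(Gf,Gh),\qquad B_{\rm p}(f,h):=\int_\fP(f\,Dh-h\,Df).
\end{equation}

We work in the exterior algebra generated by $\be_0,\dots,\be_{n-1}$, and write $[\,\cdot\,]$ for the coefficient of $\be_0\cdots\be_{n-1}$. Put $\Phi(z):=\sum_j\phi_j(z)\be_j$, $\Psi:=G\Phi$, and
\begin{equation}\label{eq:omega}
\omega:=\sum_{j<l}B(\phi_j,\phi_l)\be_j\be_l=\frac a2\iint_{s<s'}\Psi(s)\Psi(s')\,ds\,ds'+\int_\fP\Psi(t)D\Psi(t)\,dt.
\end{equation}
By de Bruijn's formulas \cite{dB55}, $Z:=[e^\omega]=\Pf[B(\phi_j,\phi_l)]$ is the total mass of the weight
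\begin{equation}\label{eq:gas}
\frac{(a/2)^{L/2}}{M!}\Big[\Psi(s_1)\cdots\Psi(s_L)\prod_{j=1}^M\Psi(t_j)D\Psi(t_j)\Big],\qquad s_1<\dots<s_L,\quad t_j\in\fP,\quad L+2M=n.
\end{equation}
We call this system \emph{the gas}, the $s_j$ its \emph{singles}, and the $t_j$ its \emph{pairs}. Let $\Delta(x):=\prod_{i<j}(x_j-x_i)$.

\begin{lemma}\label{lem:gas}
The bracket in \eqref{eq:gas} is nonnegative for all $L,M$, and $Z>0$. In \textup{(OS)} and \textup{(OG)}, the gas is the particle system itself. In \textup{(OU)} and \textup{(SU)}, the eigenvalue density is proportional to
\begin{equation}\label{eq:jpdf}
\Delta(x)\Pf[\epsilon(x_i,x_j)]\prod_jw_n(x_j),\qquad\epsilon(x,y):=-\frac1\pi\int_0^\infty m(k)\sin k(x-y)\,dk.
\end{equation}
In these two cases $\omega=\frac12\iint\epsilon(x,y)\Phi(x)\Phi(y)\,dx\,dy$, and $\Delta(x)\Pf[\epsilon(x_i,x_j)]\ge0$ for any even number of points.
\end{lemma}

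\begin{proof}
In (OS), the bracket is $2^{-M}$ times a weighted confluent Vandermonde determinant. Rescaling \eqref{eq:two} changes the fugacity from $\gamma n$ to $\gamma$. Since $(\gamma^2/2)^{L/2}2^{-M}=2^{-n/2}\gamma^L$, the two weights are proportional.

In (OG), we have $\Tr X_aX_a^T=\frac12(\Tr XX^T-\Tr X^2)$. So the rescaled matrix has the real Ginibre density of variance $2\tau$, multiplied by $\prod_je^{\lambda_j^2/4\tau}w_n(\lambda_j)$. By the Lehmann--Sommers--Edelman formula \cite{LS91,Ed97}, the weight of ordered real eigenvalues and $M$ eigenvalues $t_j\in\C_+$ is proportional to
\[
\frac{2^M}{M!}\,|\Delta(\lambda)|\prod_{j=1}^nw_n(\lambda_j)\prod_{j=1}^M\erfc(\im t_j/\sqrt\tau).
\]
This is $2^{n/2}$ times \eqref{eq:gas}.

For (OU) and (SU) we follow \cite{MP83}. Up to a constant,
\[
e^{-\Tr(H-\Pi_\beta H)^2/2\tau}=\int e^{-\Tr(H-Y)^2/2\tau}\,dY,
\]
where $Y$ runs over the range of $\Pi_\beta$. Let $x$ and $s$ be the spectra of $H$ and $Y$. By the Harish-Chandra--Itzykson--Zuber formula, the average of the integrand over unitary conjugates of $H$ is a positive multiple of $\det[g(x_i-s_j)]/(\Delta(x)\Delta(s))$. In particular this ratio is positive. By Andr\'eief's identity, $[\Psi(s_1)\cdots\Psi(s_n)]$ is then positive for $s_1<\dots<s_n$. Merging neighboring points gives the sign of \eqref{eq:gas}, and $Z>0$ follows.

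For $\beta=1$, the Jacobian of $Y$ is $|\Delta(s)|$. For $\beta=4$, each eigenvalue $t_j$ of $Y$ is double, and the Jacobian $\Delta(t)^4$ cancels the confluent form of $\Delta(s)$. In both cases, de Bruijn's formulas integrate out the spectrum of $Y$ and give \eqref{eq:jpdf}. Here $\epsilon$ is the kernel of $-\cE G^2$ or of $\partial G^2$, respectively. This is the kernel of $B$, and its Fourier multiplier is $im(k)$. The sign of $\Delta\Pf$ follows because the computation applies in every even dimension.
\end{proof}

Define the \emph{prekernel} by
\[
\kappa_n(x,y):=\sum_{j,l}\phi_j(x)C_{jl}\phi_l(y),\qquad C:=[B(\phi_j,\phi_l)]^{-1}.
\]
Write $\langle\xi\rangle:=[\xi e^\omega]/Z$. Wick's formula states that, for elements $\xi_i$ of degree one,
\begin{equation}\label{eq:wick}
\langle\xi_1\cdots\xi_{2\ell}\rangle=\Pf[\langle\xi_i\xi_j\rangle],\qquad\text{and}\qquad\langle\Phi(x)\Phi(y)\rangle=-\kappa_n(x,y).
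\end{equation}

In (OU) and (SU), let $T$ be the integral operator with kernel $\epsilon$. In (OS) and (OG), let $T:=-a\cE$ at a single and $T:=D$ at a pair. In these two cases we also set $\epsilon(s,s'):=\frac a2\sgn(s'-s)$ for two singles, and $\epsilon:=0$ otherwise. The next formula is standard \cite{Ra00,BS09,RSX13}; we include the argument to fix the signs.

\begin{proposition}\label{prop:corr}
In each model, the correlation functions are
\begin{equation}\label{eq:corr}
\Pf\left[-\begin{pmatrix}\kappa_n&T_{z'}\kappa_n\\T_z\kappa_n&T_zT_{z'}\kappa_n+\epsilon\end{pmatrix}(z_i,z_j)\right]_{i,j=1}^\ell.
\end{equation}
The pairs of the gas in \textup{(SU)} obey the same formula, with $G_xG_y\kappa_n$, $D$, $0$ in place of $\kappa_n$, $T$, $\epsilon$.
\end{proposition}

\begin{proof}
Multiplying the weight of each particle by $1+\chi(z)$ adds to $\omega$ the element
\[
\delta=\int\chi(z)\Phi(z)T\Phi(z)+\frac12\iint\chi(z)\chi(z')\epsilon(z,z')\Phi(z)\Phi(z').
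\]
The correlation function is the coefficient of $\chi(z_1)\cdots\chi(z_\ell)$ in $\langle e^\delta\rangle$. This is a sum over partial matchings of $\{1,\dots,\ell\}$. An unmatched index contributes $\Phi(z_i)T\Phi(z_i)$, and a matched couple contributes $\epsilon(z_i,z_j)\Phi(z_i)\Phi(z_j)$. By \eqref{eq:wick}, the sum is the expansion of \eqref{eq:corr} in powers of $\epsilon$. For the last statement, replace $\Phi$ by $\Psi$.
\end{proof}

\subsection{The equation}

When $a>0$, we also need the integrated kernels
\[
U_n:=(\cE G)_x\kappa_n,\qquad I_n:=(\cE G)_yU_n.
\]
Both $\kappa_n$ and $I_n$ are antisymmetric, and $U_n(x,\cdot)\in\cW_n$.

\begin{proposition}[\textbf{Equation for the prekernel}]\label{prop:eq}
Let $f\in\cW_n$ and $x\in\R$. In \textup{(SU)},
\begin{equation}\label{eq:eqS}
\int\kappa_n(x,y)(G^2f)'(y)\,dy=f(x).
\end{equation}
In the other three cases,
\begin{equation}\label{eq:eqO}
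a\int I_n(x,y)Gf(y)\,dy+B_{\rm p}(U_n(x,\cdot),f)=\cE Gf(x).
\end{equation}
\end{proposition}

\begin{proof}
The definition of $C$ gives $B(\kappa_n(x,\cdot),f)=f(x)$. In (SU), an integration by parts turns this into \eqref{eq:eqS}. For \eqref{eq:eqO}, apply $\cE G$ in the variable $x$, and note that either $\fP$ is empty or $G$ is the identity.
\end{proof}

Let $K_n$ be the reproducing kernel of $\cW_n$ in $L^2(\R)$. It is the correlation kernel of the unitary ensemble with potential $V$. For $f=K_n(\cdot,y)$, the right-hand sides above are $K_n$ and its smoothed antiderivative. This is the counterpart of \cite[Proposition~2.1]{AAL26}.

\subsection{Outline of the proof}

The kernel $K_n$ decays too slowly for us to pass to the limit under the integrals. We therefore divide out three of its zeros. This gives test functions with cubic decay, whose limits detect all frequencies in $(-\Lambda,\Lambda)$.

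Next we bound the prekernel on the whole real line, and extract a subsequential limit with frequencies in $[-\Lambda,\Lambda]$. The limiting equation has constant coefficients. It determines the limit up to an element of a finite-dimensional space. Finally, we show that any nonzero element of this space would violate a positivity property of the gas.

\section{Asymptotic analysis}\label{sec:asym}

In this section $p\in\R$ is arbitrary, so $\Lambda=\pi\rho(p)$ may vanish, and $x_n$ is a real sequence with $x_n/n\to p$. Constants $C$ do not depend on $n$. The \emph{spectrum} of a tempered function is the support of its Fourier transform. Since $\hat g$ has no zeros, $G$ is injective on tempered functions and preserves their spectrum.

\subsection{Weighted polynomials}

\begin{lemma}\label{lem:bern}
For $f\in\cW_n$ and $x,y\in\R$,
\[
|f(x+iy)|\le\|f\|e^{C|y|+Cy^2/n},\qquad\|f'\|\le C\|f\|,\qquad\|f\|\le C\|f\|_{L^2(\R)}.
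\]
If $f\ne0$, every maximum point of $|f|$ on $\R$ lies in $[-Cn,Cn]$.
\end{lemma}

\begin{proof}
Let $u(z):=\int\log|z-t|\rho(t)\,dt$. For a suitable constant $F$, the continuous function $W:=V/2-u-F$ is nonnegative on $\R$ and vanishes on the support of $\rho$. Also $W(x)/\log|x|\to\infty$. Write $f=Pw_n$. The Bernstein--Walsh inequality \cite[Theorem~III.2.1]{ST97} states that $|P(z)|\le\|f\|e^{n(u(z/n)+F)}$. Computing $u((x+iy)/n)-u(x/n)$, we obtain
\begin{equation}\label{eq:BW}
|P(x+iy)|w_n(x)\le\|f\|\exp\Big(\frac{|y|}2\int_\R\log(1+s^{-2})\,\rho\Big(\frac{x+|y|s}n\Big)ds-nW\Big(\frac xn\Big)\Big).
\end{equation}
Since $\int\log(1+s^{-2})\,ds=2\pi$, this proves the first bound and the last statement.

Let $\nu:=1+\max_{|t-x/n|\le1}|V'(t)|$. On $[x-1/\nu,x+1/\nu]$, the weight $w_n$ varies by a bounded factor. Cauchy's estimate for $P'(x)$ on a circle of radius $1/\nu$, together with \eqref{eq:BW}, gives
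\[
|f'(x)|\le C\nu\|f\|\max_{|t-x/n|\le1}e^{-nW(t)}.
\]
The right-hand side is at most $C\|f\|$, because $V'$ grows polynomially. It follows that $|f|\ge\|f\|/2$ on an interval of length $1/C$, which gives the third bound.
\end{proof}

Define
\[
\theta_n(z):=e^{V'(p)z/2}\,\frac{w_n(x_n+z)}{w_n(x_n)}.
\]
Then $\theta_n\to\theta$ locally uniformly on $\C$, where $\theta(z):=e^{iV'(p)\im z/2}$. On $\R$ we have $\theta_n\to1$ in $C^1_{\rm loc}$. Note that
\begin{equation}\label{eq:theta}
\theta(z)\theta(\bar z)=1.
\end{equation}
For $f_n\in\cW_n$, the function $f_n(x_n+z)/\theta_n(z)$ is entire. We say that $f_n$ \emph{converges at $x_n$} to $f$ if these entire functions converge to $f$ locally uniformly. This implies $f_n(x_n+\cdot)\to f$ in $C^1_{\rm loc}(\R)$. For elements of $\cW_n\otimes\cW_n$ we use the same term, dividing by $\theta_n$ in both variables.

\begin{lemma}\label{lem:montel}
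If $f_n\in\cW_n$ and $\|f_n\|\le1$, then a subsequence converges at $x_n$. Every limit satisfies $|f(x+iy)|\le e^{\Lambda|y|}$, and so has spectrum in $[-\Lambda,\Lambda]$. The same holds, in each variable, for elements of $\cW_n\otimes\cW_n$ that are bounded by $1$ on $\R^2$.
\end{lemma}

\begin{proof}
By \eqref{eq:BW} and the continuity of $\rho$, the entire functions in question are bounded by $e^{\Lambda|y|}(1+o(1))$, locally uniformly. Now apply the theorems of Montel and Paley--Wiener--Schwartz. For two variables, use \eqref{eq:BW} in each in turn.
\end{proof}

\begin{lemma}\label{lem:osc}
For $f\in\cW_n$, we have $\|f\|\le C\sup_{x,y\in\R}|\cE Gf(x)-\cE Gf(y)|$.
\end{lemma}

\begin{proof}
Otherwise there are functions $f_j\in\cW_{n_j}$ and points $y_j$ with $\|f_j\|=|f_j(y_j)|=1$, for which the supremum tends to zero. By Lemma~\ref{lem:bern} and the Arzel\`a--Ascoli theorem, a subsequence of $f_j(y_j+\cdot)$ converges locally uniformly to a bounded function $f$ with $|f(0)|=1$. The integral of $Gf$ over every interval vanishes. Hence $Gf=0$ and $f=0$, a contradiction.
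\end{proof}

\subsection{Test functions from the unitary kernel}

Assume now that $\Lambda>0$. We use the bulk universality theorem of Levin and Lubinsky \cite[Theorem~1.1]{LL08}, together with Totik's asymptotics $K_n(x_n,x_n)\to\rho(p)$ \cite{To00}. Both hold uniformly near any point around which $V'$ and $\rho$ are continuous and $\rho$ is positive. In our scaling they give
\begin{equation}\label{eq:sine}
K_n(x_n+x,x_n+y)\longrightarrow\frac{\sin\Lambda(x-y)}{\pi(x-y)},\qquad\text{locally uniformly on }\R^2.
\end{equation}
Put
\[
\varphi(z):=\frac{\sin\Lambda z}{\prod_{j=0}^3(z-j\pi/\Lambda)}.
\]

\begin{lemma}\label{lem:test}
For each $y\in\R$, there are $f_n\in\cW_n$ that converge at $x_n$ to $\varphi(\cdot-y)$ and satisfy, for $z\in\C$ and $x\in\R$,
\[
|f_n(x_n+z)|\le\frac{Ce^{C|\im z|+C(\im z)^2/n}}{(1+|z|)^3},\qquad|f_n'(x_n+x)|\le\frac C{(1+|x|)^3}.
\]
\end{lemma}

\begin{proof}
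The real function $h_n:=\pi K_n(\cdot,x_n+y)$ has squared $L^2$ norm $\pi^2K_n(x_n+y,x_n+y)\le C$. So $\|h_n\|\le C$ by Lemma~\ref{lem:bern}. By Lemma~\ref{lem:montel} and \eqref{eq:sine}, $h_n$ converges at $x_n$ to $\sin(\Lambda(z-y))/(z-y)$. It therefore has real zeros $\zeta_{n,j}$ with $\zeta_{n,j}-x_n\to y+j\pi/\Lambda$, for $j=1,2,3$.

Take $f_n(z):=h_n(z)/\prod_{j=1}^3(z-\zeta_{n,j})$. This function lies in $\cW_n$ and has the required limit. The bounds follow from this convergence for bounded $|z|$, and from Lemma~\ref{lem:bern} for large $|z|$.
\end{proof}

Let $\cT$ be the space of functions $f$ with $\hat f\in C_c^\infty(-\Lambda,\Lambda)$. By partial fractions, $\hat\varphi(k)$ is a nonzero multiple of $(1+e^{-i\pi k/\Lambda})^3$ on $(-\Lambda,\Lambda)$, and has no zeros there. So every $f\in\cT$ equals $\varphi*\psi$ for a Schwartz function $\psi$. By Fubini's theorem, the limiting equations below hold for all $f\in\cT$ once they hold for the translates of $\varphi$.

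\section{Scaling limits for the orthogonal crossovers}\label{sec:orth}

This section concerns (OU), (OS) and (OG), in which $a>0$. We take $x_n=np$, with $\rho(p)>0$.

\subsection{Spin variables and boundedness}

Define the spins of the gas by $\varsigma(x):=(-1)^{\#\{j:\,s_j<x\}}$.

\begin{lemma}\label{lem:spin}
For $x\ge y$,
\begin{equation}\label{eq:spin}
\E[\varsigma(x)\varsigma(y)]=1-2aI_n(x,y).
\end{equation}
Consequently, $I_n$, $U_n$ and $\kappa_n$ are bounded on $\R^2$, uniformly in $n$.
\end{lemma}

\begin{proof}
Inserting $\varsigma(x)\varsigma(y)$ in \eqref{eq:gas} changes the sign of $\Psi(s)$ for the singles in $(y,x)$. Let $\Psi_-$, $\Psi_0$, $\Psi_+$ be the integrals of $\Psi$ over $(-\infty,y)$, $(y,x)$, $(x,\infty)$. Then
\[
\Psi_--\Psi_+=\cE\Psi(x)+\cE\Psi(y),\qquad\Psi_0=\cE\Psi(x)-\cE\Psi(y).
\]
By \eqref{eq:omega}, the resulting change in $\omega$ is
\[
-a(\Psi_-\Psi_0+\Psi_0\Psi_+)=-a(\Psi_--\Psi_+)\Psi_0=2a\,\cE\Psi(x)\,\cE\Psi(y).
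\]
This element has square zero, so \eqref{eq:spin} follows from \eqref{eq:wick}.

The gas is a probability measure, and therefore $|I_n|\le1/a$. Lemma~\ref{lem:osc}, applied to $U_n(x,\cdot)$, bounds $U_n$. Applied once more, to $\kappa_n(\cdot,y)$, it bounds $\kappa_n$.
\end{proof}

\subsection{Identification of the limit}

Let $b(k)$ be $1$ in (OU), $\gamma^2+k^2$ in (OS), and $e^{\tau k^2}$ in (OG). This function is even and positive, and $b(0)=a$. Put
\[
I_*(r):=\frac1\pi\int_0^\Lambda\frac{\sin kr}{k\,b(k)}\,dk.
\]

\begin{proposition}\label{prop:orth}
We have $I_n(x_n+x,x_n+y)\to I_*(x-y)$, locally uniformly on $\R^2$. The function $U_n(x_n+x,\cdot)$ converges at $x_n$ to $U(x,\cdot)$, locally uniformly in $x$, where
\[
U(x,y):=-\frac1\pi\int_0^\Lambda\frac{\cos k(x-y)}{\hat G(k)b(k)}\,dk
\]
and $\hat G$ is the Fourier multiplier of $G$. The prekernel $\kappa_n$ converges at $x_n$ to $\kappa(x-y)$, with $\kappa$ as in \eqref{eq:kappa} and $m$ as in the table.
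\end{proposition}

\begin{proof}
We have $\partial_yI_n=G_yU_n$ and $\partial_xU_n=G_x\kappa_n$. By Lemmas~\ref{lem:spin} and~\ref{lem:montel} and the Arzel\`a--Ascoli theorem, every subsequence has a further subsequence along which all three kernels converge in the stated sense. Call the limits $I^\infty$, $U^\infty$, $\kappa^\infty$. They are bounded on $\R^2$, and
\begin{equation}\label{eq:chain}
\partial_yI^\infty=G_yU^\infty,\qquad\partial_xU^\infty=G_x\kappa^\infty.
\end{equation}
In particular, $I^\infty(x,\cdot)$ has spectrum in $[-\Lambda,\Lambda]$. Since $G$ is injective and $km(k)=\hat G(k)^2b(k)$, it suffices by \eqref{eq:chain} to prove that $I^\infty(x,y)=I_*(x-y)$.

\smallskip
\emph{Step 1: the limiting equation.}
Insert the functions of Lemma~\ref{lem:test} into \eqref{eq:eqO}. Lemmas~\ref{lem:bern}, \ref{lem:test} and~\ref{lem:spin} justify dominated convergence. In (OG) we also use $\erfc(y/\sqrt\tau)\le e^{-y^2/\tau}$, and the phases cancel by \eqref{eq:theta}. Thus, for $f\in\cT$,
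\[
a\int I^\infty(x,y)Gf(y)\,dy+B_{\rm p}(U^\infty(x,\cdot),f)=\cE Gf(x).
\]
Let $h:=U^\infty(x,\cdot)$. In (OS) and (OG), we have $h=\partial_yI^\infty(x,\cdot)$. In (OS), $B_{\rm p}(h,f)=\int hf'$. In (OG), a shift of contours gives
\[
B_{\rm p}(h,f)=\int_\R h(s)\int_0^\infty i\erfc(y/\sqrt\tau)\big(f(s-2iy)-f(s+2iy)\big)\,dy\,ds.
\]
The inner integral acts on $f$ by the multiplier
\[
2i\int_0^\infty\erfc(y/\sqrt\tau)\sinh(2ky)\,dy=\frac ik\big(e^{\tau k^2}-1\big).
\]
We integrate by parts and use that $G$ maps $\cT$ onto itself. In all three cases we obtain
\begin{equation}\label{eq:limO}
\int I^\infty(x,y)\,\big(b(-i\partial)f\big)(y)\,dy=\cE f(x),\qquad f\in\cT.
\end{equation}

\emph{Step 2: its solutions.}
The function $I_*(x-y)$ solves \eqref{eq:limO}, because $\frac12\sgn r=\frac1\pi\int_0^\infty k^{-1}\sin kr\,dk$. The operator $b(-i\partial)$ maps $\cT$ onto itself. Hence, for fixed $x$, the bounded function $y\mapsto I^\infty(x,y)-I_*(x-y)$ has spectrum in $\{\pm\Lambda\}$. It is therefore a combination of $\cos\Lambda y$ and $\sin\Lambda y$. By antisymmetry the same is true in $x$, and for some real $c$,
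\[
I^\infty(x,y)=I_*(x-y)+c\sin\Lambda(x-y).
\]

\emph{Step 3: positivity.}
By \eqref{eq:spin}, the function
\[
\Gamma(r):=1-2aI_*(|r|)-2ac\sin\Lambda|r|
\]
is a pointwise limit of positive semidefinite kernels, so it is positive definite. Consequently,
\[
\int_0^\infty\Gamma(r)e^{-\eta r}\cos kr\,dr\ge0\qquad\text{for all }\eta>0,\ k\in\R.
\]
Take $k=\Lambda\pm\eta$ and let $\eta\to0$. Since $I_*(r)\to1/(2a)$ as $r\to\infty$, the part $1-2aI_*$ contributes $o(1/\eta)$. On the other hand,
\[
\int_0^\infty e^{-\eta r}\sin\Lambda r\,\cos(\Lambda\pm\eta)r\,dr=\mp\frac1{4\eta}+O(1).
\]
Thus $\pm ac/(2\eta)+o(1/\eta)\ge0$ for both signs, and $c=0$.
\end{proof}

\subsection{Proofs of the theorems}\label{sec:odd}

\begin{proof}[Proof of Theorem~\ref{thm:PM} for $\beta=1$, and of Theorems~\ref{thm:two} and~\ref{thm:real}]
First let $n$ be even. Apart from $\epsilon$, each entry of \eqref{eq:corr} is obtained from $\kappa_n$, $U_n$ or $I_n$. In (OU) this is done by applying $G$, and in (OS) and (OG) by applying $D$ in a variable that has not been integrated. So all entries converge, by Proposition~\ref{prop:orth} and Lemma~\ref{lem:spin}.

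In (OG), the two rows and columns of a point $z\in\C_+$ acquire the factors $\theta(z)$ and $\theta(\bar z)$. These cancel in the Pfaffian by \eqref{eq:theta}.

The limits are obtained from
\begin{equation}\label{eq:four}
\kappa(x-y)=\frac1{2\pi i}\,\mathrm{p.v.}\!\int_{-\Lambda}^\Lambda e^{ikx}e^{-iky}\frac{dk}{m(k)}
\end{equation}
by applying $T$ under the integral sign, with $\cE e^{ikx}$ read as $e^{ikx}/(ik)$. In (OU), $T$ multiplies $e^{ikx}$ by $im(k)$. This gives the entries $\pm S$ and, with \eqref{eq:jpdf}, the entry $J$. In (OS), $T$ multiplies $e^{ikx}$ by $im_q(k)$ at a particle of charge $q$. In (OG), it sends $e^{ikz}$ to $t_z(k)$. These are the stated kernels.

For odd $n$, adjoin a formal basis element $\phi_n$, which represents a unit mass at $+\infty$. It vanishes at all finite points, and we set
\[
G\phi_n=\phi_n,\qquad D\phi_n=0,\qquad\cE\phi_n=-\tfrac12,\qquad B(f,\phi_n)=-B(\phi_n,f)=\frac a2\int f.
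\]
This adds $\frac a2\int\Psi(s)\be_n\,ds$ to $\omega$, which is de Bruijn's bordering. Up to a constant factor, $[e^\omega]$ is then the mass of \eqref{eq:gas}, now with $L$ odd, and the Pfaffian in \eqref{eq:jpdf} is bordered in the same way. With these rules, Propositions~\ref{prop:corr} and~\ref{prop:eq} and identity \eqref{eq:spin} keep their proofs; the mass at $+\infty$ is counted in $\Psi_+$.

The functions $\kappa_n(\cdot,y)$ and $U_n(x,\cdot)$ still belong to $\cW_n$. Their images under $\cE G$ differ from $U_n(\cdot,y)$ and $I_n(x,\cdot)$ by constants. Lemma~\ref{lem:osc} is insensitive to such constants, so the rest of the argument is unchanged.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
At a point $p$ with $\rho(p)>0$, the limiting density of singles is
\[
\rho_1(p)=\frac1\pi\int_0^\Lambda\frac a{b(k)}\,dk.
\]
The limiting density of pairs is $\frac12(\rho(p)-\rho_1(p))$. In (OG) this is after integration over the imaginary part, using the multiplier computed in Step~1. Fatou's lemma gives
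\[
\liminf\E L/n\ge\int\rho_1,\qquad\liminf2\E M/n\ge1-\int\rho_1.
\]
As $L+2M=n$, we conclude that $\E L/n\to\int\rho_1$. Evaluating $\rho_1$ gives the two formulas.
\end{proof}

\section{Scaling limit for the symplectic crossover}\label{sec:symp}

In (SU) the gas has no singles, so there are no spins. We use two other consequences of positivity. Put $\tilde\kappa_n:=G_xG_y\kappa_n$. By Lemma~\ref{lem:gas} and \eqref{eq:wick},
\begin{equation}\label{eq:pfpos}
\Pf[-\tilde\kappa_n(s_i,s_j)]_{i,j=1}^{2\ell}=\langle\Psi(s_1)\cdots\Psi(s_{2\ell})\rangle\ge0\qquad\text{for }s_1<\dots<s_{2\ell}.
\end{equation}
Next, expand $\langle\Phi(x)\Phi(y)\rangle$ using $\omega=\frac12\iint\epsilon\,\Phi\Phi$. This gives a Heine-type formula, as in \cite{BS06}: we have $\kappa_n(x,y)=(x-y)A_n(x,y)$, where
\[
A_n(x,y):=\frac{w_n(x)w_n(y)}{(n-2)!\,Z}\int_{\R^{n-2}}\Delta(u)\Pf[\epsilon(u_i,u_j)]\prod_j(x-u_j)(y-u_j)w_n(u_j)\,du.
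\]
This function lies in $\cW_n\otimes\cW_n$. By Lemma~\ref{lem:gas} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
|A_n(x,y)|\le\alpha_n:=\max_{t\in\R}A_n(t,t),\qquad x,y\in\R.
\end{equation}

For $\Lambda>0$, let $E_\Lambda$ be the span of $1$, $\cos\Lambda y$, $\sin\Lambda y$, $y\cos\Lambda y$ and $y\sin\Lambda y$. Suppose that $h(y)=O(1+|y|)$ has spectrum in $[-\Lambda,\Lambda]$. Then
\begin{equation}\label{eq:liouville}
\int hf'=0\quad\text{for all }f\in\cT\qquad\Longrightarrow\qquad h\in E_\Lambda.
\end{equation}
Indeed, the spectrum of $h'$ lies in $\{\pm\Lambda\}$, and the growth of $h$ limits the degrees.

\subsection{Boundedness}

\begin{lemma}\label{lem:alpha}
The sequence $\alpha_n$ is bounded.
\end{lemma}

\begin{proof}
Suppose that $\alpha_n\to\infty$ along a subsequence, and choose $x_n$ with $A_n(x_n,x_n)=\alpha_n$. By \eqref{eq:CS}, $x_n$ is a maximum point of $|A_n(\cdot,x_n)|$, so $|x_n|\le Cn$ by Lemma~\ref{lem:bern}. Passing to a further subsequence, we may assume that $x_n/n$ tends to some point $p$, and that $A_n/\alpha_n$ converges at $x_n$ to a bounded function $A$ with $A(0,0)=1$. In this proof, $\Lambda=\pi\rho(p)$ refers to this point and may be zero.

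We claim that $\kappa^*(x,y):=(x-y)A(x,y)$ has finite rank. If $\Lambda=0$, then $A\equiv1$ by Lemma~\ref{lem:montel} and Liouville's theorem. If $\Lambda>0$, insert the functions of Lemma~\ref{lem:test} into \eqref{eq:eqS} and divide by $\alpha_n$. Their cubic decay and \eqref{eq:CS} allow us to pass to the limit, which gives $\int\kappa^*(x,y)(G^2f)'(y)\,dy=0$ for $f\in\cT$. By \eqref{eq:liouville}, $\kappa^*(x,\cdot)\in E_\Lambda$ for every $x$, proving the claim.

It follows that
\[
G_xG_y\kappa^*(x,y)=\sum_{i,j=1}^{2r}c_{ij}u_i(x)u_j(y),\qquad r\ge1,
\]
where $(c_{ij})$ is antisymmetric and invertible, and the $u_i$ are linearly independent entire functions. By \eqref{eq:CS} and dominated convergence, $\tilde\kappa_n(x_n+x,x_n+y)/\alpha_n$ converges to this function locally uniformly, with all derivatives.

Consider the $\ell$-point function of the pairs of the gas at $x_n+t_1,\dots,x_n+t_\ell$, divided by $\alpha_n^\ell$. By Proposition~\ref{prop:corr}, it converges locally uniformly to $\Pf(-\mathbf Uc\mathbf U^T)$. Here $\mathbf U$ is the $2\ell\times2r$ matrix with rows $(u_j(t_i))_j$ and $(\frac12u_j'(t_i))_j$. For $\ell=r+1$ the limit vanishes. For $\ell=r$ it is nonnegative and equals $\pm\Pf(c)\det\mathbf U$. This determinant is not identically zero on $[0,1]^r$. Indeed, dividing it by $\Delta(t)^4$ and merging the $t_i$ gives a nonzero multiple of the Wronskian of $u_1,\dots,u_{2r}$.

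Let $N$ be the number of pairs in $[x_n,x_n+1]$. Integrating the two correlation functions, we find a constant $c_0>0$ such that, for large $n$,
\[
\E N^r\ge c_0\alpha_n^r,\qquad\E N^{r+1}\le C+C\,\E[N(N-1)\cdots(N-r)]=o(\alpha_n^{r+1}).
\]
This contradicts Jensen's inequality $\E N^{r+1}\ge(\E N^r)^{(r+1)/r}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:PM} for $\beta=4$}

We return to $x_n=np$ with $\rho(p)>0$. By Lemma~\ref{lem:alpha} we have $|\kappa_n(x,y)|\le C|x-y|$. By Lemma~\ref{lem:montel}, applied to $A_n$, every subsequence has a further subsequence along which $\kappa_n(x_n+x,x_n+y)$ converges locally uniformly. The limit $\kappa^\infty$ has spectrum in $[-\Lambda,\Lambda]$ in each variable.

Put $\tilde\kappa:=G_xG_y\kappa^\infty$. We pass to the limit in \eqref{eq:eqS} as in the previous proof, and apply $G_x$. This gives
\[
\int\tilde\kappa(x,y)f'(y)\,dy=f(x),\qquad f\in\cT.
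\]
One solution is $\sigma(x-y)$, where $\sigma(r):=\frac1\pi\int_0^\Lambda k^{-1}\sin kr\,dk$. By \eqref{eq:liouville}, the antisymmetric function
\[
h(x,y):=\tilde\kappa(x,y)-\sigma(x-y)
\]
belongs to $E_\Lambda$ in each variable. We show that $h=0$.

The inequality \eqref{eq:pfpos} passes to the limit. For $\ell=1$, it says that $\tilde\kappa(x,y)\ge0$ when $y<x$. So $h(x,y)$ is bounded below as $y\to-\infty$. This excludes the terms $y\cos\Lambda y$ and $y\sin\Lambda y$. Hence $h$ has period $2\pi/\Lambda$ in each variable.

Fix $x,y\in\R$ and $\ell\ge1$. For a large integer $R$, take $s_j=x+2\pi Rj/\Lambda$ for odd $j$, and $s_j=y+2\pi Rj/\Lambda$ for even $j$. As $R\to\infty$, we have $-\sigma(s_i-s_j)\to\frac12\Sigma_{ij}$, where $\Sigma_{ij}:=\sgn(j-i)$. Let $\mathbf o,\mathbf d\in\{0,1\}^{2\ell}$ be the indicator vectors of the odd and the even indices. Then \eqref{eq:pfpos} yields
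\[
0\le\Pf\big(\Sigma-2h(x,y)(\mathbf o\mathbf d^T-\mathbf d\mathbf o^T)\big)=1+2h(x,y)\,\mathbf o^T\Sigma^{-1}\mathbf d=1-2\ell\,h(x,y).
\]
Here we used $\Pf\Sigma=1$ and $(\Sigma^{-1})_{ij}=(-1)^{i+j}\sgn(j-i)$. Letting $\ell\to\infty$ gives $h\le0$, and antisymmetry forces $h=0$.

Since $G$ is injective, $\kappa^\infty(x,y)=\kappa(x-y)$ with $m(k)=ke^{-\tau k^2}$. The full sequence therefore converges. The operator $T=\partial G^2$ is convolution with a Schwartz function, so the bound $|\kappa_n(x,y)|\le C|x-y|$ gives convergence of all entries in \eqref{eq:corr}. As $T$ multiplies $e^{ikx}$ by $im(k)$, formulas \eqref{eq:four} and \eqref{eq:jpdf} identify the limits as $-\kappa$, $\pm S$ and $J$. \qed

\begin{thebibliography}{99}\footnotesize

\bibitem{ABK22} G. Akemann, S.-S. Byun and N.-G. Kang, \emph{Scaling limits of planar symplectic ensembles}, SIGMA \textbf{18} (2022), 007.

\bibitem{ACV18} G. Akemann, M. Cikovic and M. Venker, \emph{Universality at weak and strong non-Hermiticity beyond the elliptic Ginibre ensemble}, Comm. Math. Phys. \textbf{362} (2018).

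\bibitem{Am26} Y. Ameur, \emph{Bulk universality of scaling limits for the almost Hermitian Coulomb gas}, arXiv:2610.25364.

\bibitem{AAL26} C. Atacan, N. Ayg\"un and Y.-W. Lee, \emph{Scaling limits for products of induced symplectic Ginibre matrices}, arXiv:2611.25885.

\bibitem{BS09} A. Borodin and C. D. Sinclair, \emph{The Ginibre ensemble of real random matrices and its scaling limits}, Comm. Math. Phys. \textbf{291} (2009).

\bibitem{BS06} A. Borodin and E. Strahov, \emph{Averages of characteristic polynomials in random matrix theory}, Comm. Pure Appl. Math. \textbf{59} (2006).

\bibitem{BEY14} P. Bourgade, L. Erd\H{o}s and H.-T. Yau, \emph{Universality of general $\beta$-ensembles}, Duke Math. J. \textbf{163} (2014).

\bibitem{dB55} N. G. de Bruijn, \emph{On some multiple integrals involving determinants}, J. Indian Math. Soc. \textbf{19} (1955).

\bibitem{BKLL23} S.-S. Byun, N.-G. Kang, J. O. Lee and J. Lee, \emph{Real eigenvalues of elliptic random matrices}, Int. Math. Res. Not. (2023), arXiv:2105.11110.

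\bibitem{Ca26} C. Campbell, \emph{Counting fluctuations in the GOE--GUE crossover}, arXiv:2611.29135.

\bibitem{CW25} J. Cronvall and A. Wennman, \emph{A direct approach to soft and hard edge universality for random normal matrices}, arXiv:2511.18628.

\bibitem{DHR17} M. Dal Borgo, E. Hovhannisyan and A. Rouault, \emph{Asymptotic results in solvable two-charge models}, arXiv:1707.00586.

\bibitem{DG07} P. Deift and D. Gioev, \emph{Universality in random matrix theory for orthogonal and symplectic ensembles}, Int. Math. Res. Pap. (2007).

\bibitem{DKM98} P. Deift, T. Kriecherbauer and K. T.-R. McLaughlin, \emph{New results on the equilibrium measure for logarithmic potentials in the presence of an external field}, J. Approx. Theory \textbf{95} (1998).

\bibitem{DKMVZ99} P. Deift, T. Kriecherbauer, K. T.-R. McLaughlin, S. Venakides and X. Zhou, \emph{Uniform asymptotics for polynomials orthogonal with respect to varying exponential weights and applications to universality questions in random matrix theory}, Comm. Pure Appl. Math. \textbf{52} (1999).

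\bibitem{Dy62} F. J. Dyson, \emph{A Brownian-motion model for the eigenvalues of a random matrix}, J. Math. Phys. \textbf{3} (1962).

\bibitem{Ed97} A. Edelman, \emph{The probability that a random real Gaussian matrix has $k$ real eigenvalues, related distributions, and the circular law}, J. Multivariate Anal. \textbf{60} (1997).

\bibitem{Ef97} K. B. Efetov, \emph{Directed quantum chaos}, Phys. Rev. Lett. \textbf{79} (1997).

\bibitem{Fo84} P. J. Forrester, \emph{An exactly solvable two component classical Coulomb system}, J. Austral. Math. Soc. Ser. B \textbf{26} (1984).

\bibitem{FL19} P. J. Forrester and S.-H. Li, \emph{Classical skew orthogonal polynomials in a two-component log-gas with charges $+1$ and $+2$}, arXiv:1910.08882.

\bibitem{FN08} P. J. Forrester and T. Nagao, \emph{Skew orthogonal polynomials and the partly symmetric real Ginibre ensemble}, J. Phys. A \textbf{41} (2008).

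\bibitem{LS91} N. Lehmann and H.-J. Sommers, \emph{Eigenvalue statistics of random real matrices}, Phys. Rev. Lett. \textbf{67} (1991).

\bibitem{LL08} E. Levin and D. S. Lubinsky, \emph{Universality limits in the bulk for varying measures}, Adv. Math. \textbf{219} (2008).

\bibitem{MP83} M. L. Mehta and A. Pandey, \emph{On some Gaussian ensembles of Hermitian matrices}, J. Phys. A \textbf{16} (1983).

\bibitem{PM83} A. Pandey and M. L. Mehta, \emph{Gaussian ensembles of random Hermitian matrices intermediate between orthogonal and unitary ones}, Comm. Math. Phys. \textbf{87} (1983).

\bibitem{Ra00} E. M. Rains, \emph{Correlation functions for symmetrized increasing subsequences}, arXiv:math/0006097.

\bibitem{RSX13} B. Rider, C. D. Sinclair and Y. Xu, \emph{A solvable mixed charge ensemble on the line: global results}, Probab. Theory Related Fields \textbf{155} (2013).

\bibitem{ST97} E. B. Saff and V. Totik, \emph{Logarithmic Potentials with External Fields}, Springer, 1997.

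\bibitem{Sh11} M. Shcherbina, \emph{Orthogonal and symplectic matrix models: universality and other properties}, Comm. Math. Phys. \textbf{307} (2011).

\bibitem{SS14} C. Shum and C. D. Sinclair, \emph{A solvable two-charge ensemble on the circle}, preprint (2014).

\bibitem{To00} V. Totik, \emph{Asymptotics for Christoffel functions with varying weights}, Adv. in Appl. Math. \textbf{25} (2000).

\bibitem{TZ14} R. Tribe and O. Zaboronski, \emph{The Ginibre evolution in the large-$N$ limit}, J. Math. Phys. \textbf{55} (2014).

\bibitem{MPE26} \emph{Universality of the Mehta--Pandey ensembles}, preprint (2026), arXiv:2612.06497.

\bibitem{Wi99} H. Widom, \emph{On the relation between orthogonal, symplectic and unitary matrix ensembles}, J. Stat. Phys. \textbf{94} (1999).

\end{thebibliography}
\end{document}
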